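\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}
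\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\title{A positive butterfly velocity for lattices of coupled random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the \emph{out-of-time-ordered correlator} (OTOC) for a time-independent many-body Hamiltonian on a lattice of dimension $d\ge2$. Each site carries $N$ levels, and neighbouring sites interact through independent Wigner matrices with a small but fixed coupling $\lambda$. We prove that operators spread ballistically. The OTOC is negligible at distances $|y|\ge C\lambda^2t$, and it is saturated at every site with $|y|\le c\lambda^2t$. The second statement is a converse to the Lieb--Robinson bound. The estimates are uniform in the volume and hold for times up to a power of $N$, hence for all times in the limit $N\to\infty$. The main tool is an exact flux identity for a quantum growth process. We combine it with a Peierls argument to control the rare regions where energy conservation blocks the growth.
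\end{abstract}

\maketitle

\section{Introduction}

In a quantum system with local interactions, an observable $A$ placed at the origin spreads over ever larger regions under the Heisenberg evolution $A(t):=\ee^{-\ii tH}A\ee^{\ii tH}$. One follows this process with a second observable $B$, placed at a site $y$, and the \emph{out-of-time-ordered correlator (OTOC)}
\begin{equation}\label{eq:otoc}
\cC_{A,B}(t):=\tfrac12\big\langle|[A(t),B]|^2\big\rangle=\langle A(t)^2B^2\rangle-\langle A(t)BA(t)B\rangle ,
\end{equation}
where $\langle\cdot\rangle$ is the normalized trace. For a chaotic system and traceless $A,B$, the expected picture is a cone. The OTOC should be negligible for $|y|>v_Bt$ and close to $\langle A^2\rangle\langle B^2\rangle$ for $|y|<v_Bt$, where $v_B>0$ is the \emph{butterfly velocity} \cite{RS,XS}.

That nothing happens outside some cone is the Lieb--Robinson theorem \cite{LR}; see \cite{CLY} for its many refinements. The converse, that operators really spread at a positive speed and fill a cone, fails for commuting or localized Hamiltonians, so any proof has to use chaos. Ballistic fronts have been computed for random circuits \cite{NVH,vK}, for Floquet circuits of large local dimension \cite{CDC} and for dual-unitary circuits \cite{CL}. None of these models conserves energy. For time-independent chaotic Hamiltonians, the evidence comes from numerics \cite{XS} and from diagrammatic calculations \cite{AFI,GQS}. Rigorous results concern other signatures of chaos, such as operator growth in imaginary time \cite{Bouch} or the spectral ramp of a clock Hamiltonian \cite{Ipp}. We know of no proof of a positive butterfly velocity, with saturation behind the front, for a time-independent lattice Hamiltonian with generic interactions.

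Random matrices are a natural place to look for one. Cipolloni, Erd\H{o}s and Henheik \cite{CEH} determined the OTOC when $H$ is a single Wigner matrix. They also pointed out what such a mean field model misses: its thermalisation and scrambling times are comparable, while for local interactions the scrambling time should grow with the system size. Morampudi and Laumann \cite{ML} brought locality into random matrix theory by placing independent random matrices on the bonds of a lattice of $N$-level systems, with the aim of treating the Hamiltonian versions of the circuit problems. As $N\to\infty$, the moments of such models obey a mixture of free and classical independence \cite{Mlo,ML,CC}. Their dynamics has been solved for a few interacting terms \cite{BML,Pol1} and investigated numerically for chains \cite{Pol1}; see also \cite{Pol2}.

In this paper we establish the cone for a model of this type,
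\begin{equation}\label{eq:H}
H=\sum_{x}D_x+\lambda\sum_{e=\{x,y\}}W_e ,
\end{equation}
in every dimension $d\ge2$. The on-site terms $D_x$ have a smooth density of states, and the nearest neighbour couplings $W_e$ are Wigner matrices. Theorem~\ref{thm:main} shows that the front lies between $c\lambda^2t$ and $C\lambda^2t$. We stress that $\lambda$ stays fixed as $t$ grows. A weak coupling limit \cite{Dav} would only reach times of order $\lambda^{-2}$, when the front has moved by a bounded number of sites.

The main obstacle is energy conservation. The rate at which an operator crosses a bond depends on the energy available there, and it has no positive lower bound. Such \emph{cold} regions are rare but long-lived; see \cite{MDGV} for the physics of related rare regions. We have no mixing estimate for the energy, and the proof avoids the need for one.

Our main tool is a representation of the limit $N\to\infty$ as a quantum deposition process, in which the Hamiltonian piles up and removes bonds. The distance of the OTOC from saturation is controlled by the probability that $y$ is not in the \emph{causal cluster} of the origin. This cluster is not a Markov process, and it can shrink. However, the probability flux into each site is an exactly positive quadratic form in time. We bound this form from below by the surface area of the cluster, using a Peierls argument that allows for non-commuting rates. The outcome is an inequality of the type $\partial_tv\ge c\lambda^2|\nabla v|$ for the coarse-grained density of the cluster.

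Several ingredients are adapted from elsewhere. The deposited configurations are Viennot's heaps \cite{Vie}, which already appear in \cite{ML}, and the cluster is a quantum analogue of Richardson's model \cite{Ric}. Decay of memory is proved with a positive commutator, in the manner of \cite{Mou,HSS}. The finite-$N$ error is controlled by the polynomial method of \cite{CGTV,CGV}.

\subsection*{Notations}
We write $|x-y|$ for the graph distance, $x\sim y$ for neighbours, and $B_r(X)$ for the set of sites within distance $r$ of $X$. The set of edges with exactly one endpoint in $S$ is $\partial S$. Unless stated otherwise, the constants $c,C>0$ and those implicit in $\lesssim$ depend only on $d$ and on the distributions in Assumption~\ref{ass}. Constants $C_\lambda$ may also depend on $\lambda$. No constant depends on $N$ or on the volume.

\section{Main results}

Let $\Lambda=(\Z/L\Z)^d$ with $L\ge3$. We consider \eqref{eq:H} on $\bigotimes_{x\in\Lambda}\C^N$, where $D_x$ acts on the factor $x$, and $W_e$ acts on the two factors of the edge $e$.

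\begin{assumption}\label{ass}
Let $\rho$ be a probability density such that $\sqrt\rho$ is a Schwartz function and $\int\ee^{cE^2}\rho(E)\dd E<\infty$ for some $c>0$. All random variables below are independent.
\begin{itemize}
\item[(i)] $D_x=O_x\,\mathrm{diag}(E_{x,1},\dots,E_{x,N})\,O_x^*$, where $O_x$ is Haar unitary and each $E_{x,i}$ has density $\rho$.
\item[(ii)] $W_e$ is a real symmetric or complex Hermitian $N^2\times N^2$ Wigner matrix. Its diagonal and off-diagonal entries are distributed as $N^{-1}\chi_{\rm d}$ and $N^{-1}\chi_{\rm od}$. Here $\chi_{\rm d},\chi_{\rm od}$ are centered, all their moments are finite, and $\E|\chi_{\rm od}|^2=1$.
\end{itemize}
\end{assumption}

For example, $\rho$ may be Gaussian. It may also have compact support, in which case each term of $H$ has norm of order at most one with high probability.

\begin{theorem}[Ballistic spreading]\label{thm:main}
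Let $d\ge2$. There are $\lambda_0,c_0,C_0>0$, depending only on $d$ and $\rho$, with the following property. For every $0<\lambda\le\lambda_0$ and every $L$ there is a deterministic function $F(y,t)\in[0,1]$, independent of $N$, such that
\begin{equation}\label{eq:main}
\E\Big|\cC_{A,B}(t)-\langle A^2\rangle\langle B^2\rangle\big[1-F(y,t)\big]\Big|^2\lesssim\frac{(t+\log N)^{8d+8}}{N}
\end{equation}
for all $N\ge3$, $t\ge0$, $y\ne0$, and all deterministic traceless self-adjoint $A,B$ of norm at most one acting on the sites $0$ and $y$, respectively. Moreover,
\begin{align}
1-F(y,t)&\le\ee^{2(C_0\lambda^2t-|y|)}&&\text{for all } y\neq0,\label{eq:outer}\\
F(y,t)&\le C_\lambda\,t^{-1/20}&&\text{for all } 0<|y|\le c_0\lambda^2t.\label{eq:inner}
\end{align}
\end{theorem}

The central assertion is \eqref{eq:inner}. The proof is given in Section~\ref{sec:pfmain}.

\begin{remark}\label{rmk}
We comment on the scope of the theorem.
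\begin{itemize}
\item[(i)] \emph{[Velocity]} The two cones have the same order in $\lambda$. The Lieb--Robinson bound only gives an outer velocity of order $\lambda$. We do not prove that the front has a single limiting velocity in each direction.
\item[(ii)] \emph{[Range of validity]} The bounds \eqref{eq:outer}--\eqref{eq:inner} hold for all times. At finite $N$, the estimate \eqref{eq:main} is informative for $t\ll N^{1/(8d+8)}$. The limit $t\to\infty$ at fixed $N$ remains open. No exponent has been optimized.
\end{itemize}
\end{remark}

\subsection{Physical interpretation of Theorem~\ref{thm:main}}
Fix $\lambda$, and let $L\to\infty$ with $N\ge L^{8d+9}$. Then the error in \eqref{eq:main} tends to zero for all $t\lesssim L/\lambda^2$, and we see two regimes.
\begin{itemize}
\item[(i)] [\textbf{Growth}] For $1\ll t\le cL/\lambda^2$, the number of sites occupied by $A(t)$, measured by $\sum_{y\neq 0}[1-F(y,t)]$, is of order $(\lambda^2t)^d$.
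\item[(ii)] [\textbf{Saturation}] At $t=CL/\lambda^2$, the OTOC equals $\langle A^2\rangle\langle B^2\rangle+o(1)$ at any site. This is the long-time value found in \cite{CEH} for a single Wigner matrix.
\end{itemize}
In particular, the scrambling time of the whole system is of order $L/\lambda^2$.

\subsection{Chains, general graphs and strong coupling}
For $d=1$ or large $\lambda$ we do not obtain a linear cone. We can still exclude localization, with a polynomial rate.

\begin{theorem}[General graphs]\label{thm:graph}
Let $\Lambda\ni0$ be a finite connected graph with degrees at most $\Delta$, and let $\lambda>0$ be arbitrary. Then \eqref{eq:main} holds with right-hand side $C|\Lambda|^8(t+\log N)^8/N$, and
\[
\frac1T\int_0^TF(y,t)^2\,\dd t\le C|y|\,T^{-2/5},\qquad T\ge1.
\]
Here $C$ depends only on $\Delta$, $\lambda$ and the distributions in Assumption~\ref{ass}.
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}: The causal cluster}

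The constructions in this section make sense on any finite graph and for any $\lambda>0$.

\subsection{Preliminaries on the large-$N$ limit}\label{sec:prelim}
Let $\mathfrak h:=L^2(\R,\dd\sigma)$ and $\phi(\sigma):=(2\pi)^{-1/2}\int\ee^{\ii E\sigma}\sqrt{\rho(E)}\,\dd E$. Thus $\phi$ is a Schwartz function, and $-\ii\partial_\sigma$ has distribution $\rho$ in the state $\phi$. A \emph{cell} is an edge or a one-point subset of $\Lambda$. Let $I_x$ consist of the cells containing $x$ and one extra symbol $\circ$. Define
\[
\mathfrak F_x:=\bigoplus_{n\ge0}\big(\mathfrak h\otimes\C^{I_x}\big)^{\otimes n}\otimes\mathfrak h,\qquad
\mathfrak F:=\bigotimes_{x\in\Lambda}\mathfrak F_x,\qquad \Omega:=\bigotimes_{x\in\Lambda}\phi .
\]
We view $\mathfrak F_x$ as a \emph{stack} of labels from $I_x$, separated by \emph{clocks} $\sigma$, with the top on the left. Let $\sD_x$ be $-\ii\partial_\sigma$ acting on the top clock. For $\alpha\in I_x$, let $l_{x,\alpha}\xi:=\phi\otimes\delta_\alpha\otimes\xi$. Then
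\begin{equation}\label{eq:rel}
l_{x,\alpha}^*\,g(\sD_x)\,l_{x,\beta}=\delta_{\alpha\beta}\int g\rho
\end{equation}
for bounded Borel functions $g$. For a cell $e$, set
\[
l_e:=\prod_{x\in e}l_{x,e},\qquad w_e:=l_e+l_e^*,\qquad m_e:=\prod_{x\in e}l_{x,\circ},\qquad \tr_e(Z):=m_e^*Zm_e .
\]
We write $x$ for the cell $\{x\}$. The operator $w_e$ models $W_e$, and $\tr_e$ models the normalized partial trace over $e$. For an edge $e=\{x,y\}$ we have $\tr_e=\tr_x\tr_y$.

A \emph{monomial} is a finite product of operators $w_e$ and $g(\sD_x)$. Let $\cM_X$ be the von Neumann algebra generated by the $w_e$ with $e\subset X$ and the $g(\sD_x)$ with $x\in X$. Put $\tau(Z):=\langle\Omega,Z\Omega\rangle$ and $\|Z\|_2:=\|Z\Omega\|$. The following rules are proved in Appendix~\ref{app:alg}.

\begin{lemma}[Contraction rules]\label{lem:alg}
The state $\tau$ is a trace on $\cM_\Lambda$. The map $\tr_e$ is a $\tau$-preserving conditional expectation from $\cM_\Lambda$ onto $\cM_{\Lambda\setminus e}$, and it maps $\cM_X$ into $\cM_{X\setminus e}$. For every monomial $Z$,
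\begin{align}
l_e^*Z\Omega&=\sum_{Z=Z_1w_eZ_2}\tr_e(Z_1)Z_2\Omega,\label{eq:c1}\\
l_e^*Zl_e&=\tr_e(Z)+\sum_{Z=Z_1w_eZ_2}\big[l_e^*Z_1\tr_e(Z_2)+\tr_e(Z_1)Z_2l_e\big]-\sum_{Z=Z_1w_eZ_2w_eZ_3}\tr_e(Z_1)Z_2\tr_e(Z_3).\label{eq:c2}
\end{align}
The sums run over the occurrences of $w_e$ in $Z$.
\end{lemma}

We now define
\[
\sH:=\sum_x\sD_x+\lambda\sum_{e\text{ edge}}w_e,\qquad U(t):=\ee^{-\ii t\sH},\qquad\psi(t):=U(t)\Omega,\qquad k_e(t):=\tr_e(U(t)).
\]
Applied to the Dyson series of $U(t)$, the rule \eqref{eq:c1} gives, for every edge $e$,
\begin{equation}\label{eq:renewal}
l_e^*\psi(t)=-\ii\lambda\int_0^tk_e(t-s)\psi(s)\,\dd s .
\end{equation}
The observables are modelled by the one-point cells. Let $a(t):=U(t)w_0U(-t)$ and, for $y\ne0$,
\begin{equation}\label{eq:F}
F(y,t):=\tau\big(w_y\,a(t)\,w_y\,a(t)\big)=\|\tr_y\,a(t)\|_2^2\in[0,1].
\end{equation}
The second equality follows from \eqref{eq:c1}. The next result is proved in Appendix~\ref{app:N}.

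\begin{proposition}[Large-$N$ limit]\label{prop:N}
The function \eqref{eq:F} satisfies \eqref{eq:main} for $\lambda\le1$. It also satisfies the variant of \eqref{eq:main} in Theorem~\ref{thm:graph}.
\end{proposition}

The smoothness of $\rho$ enters through the following estimate, proved in Section~\ref{sec:memory}.

\begin{lemma}[Decay of memory]\label{lem:decay}
Let $\Lambda$ be the torus, $p:=30d$, and let $\lambda$ be sufficiently small. Then
\[
\|k_e(t)\|\le\|\tr_xU(t)\|\lesssim(1+|t|)^{-p},\qquad x\in e,\quad t\in\R .
\]
The bound remains valid, with the same constant, if any set of edges is deleted from $\sH$.
\end{lemma}

We also use the Lieb--Robinson bound in the following standard form, which allows unbounded on-site terms \cite{LR,NSY}. Let $Z$ act on a cell $e$, let $r\ge1$, and suppose that the edge terms at distance at most $r-1$ from $e$ have norm at most $3\lambda$. Let $Z'(t)$ be the evolution of $Z$ after deleting any set of edges at distance at least $r-1$ from $e$. Then
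\begin{equation}\label{eq:LR}
\|Z(t)-Z'(t)\|\le\|Z\|\,(C\lambda|t|/r)^r .
\end{equation}
This applies to $\sH$ as well as to $H$, since $\mathfrak F$ is a tensor product over the sites.

\subsection{Growth of the causal cluster}
A \emph{word} is a finite sequence $(e_1,\dots,e_n)$ of cells. Applying $l_{e_1},\dots,l_{e_n}$ to $\Omega$, in this order, produces a sequence of labels on each stack. Let $\cH\subset\mathfrak F$ be the closed span of the label configurations obtained in this way, with arbitrary wave functions for the clocks.

Suppose that $e$ is the top label at every site of $e$. Then the last occurrence of $e$ in the word is followed only by cells disjoint from $e$, so it can be moved to the end. Hence $\cH$ is invariant under $l_e^*$, and therefore under $\cM_\Lambda$. By induction on the length, it also follows that two words produce the same configuration exactly when they differ by exchanges of adjacent disjoint cells.

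The \emph{causal cluster} of a word is $S:=S_n$, where
\[
S_0:=\{0\},\qquad S_j:=\begin{cases}S_{j-1}\cup e_j&\text{if }e_j\cap S_{j-1}\ne\emptyset,\\ S_{j-1}&\text{otherwise.}\end{cases}
\]
The exchanges do not affect $S$, so functions of $S$ act as operators on $\cH$. They commute with all $\sD_x$. We write $\PP_t$ and $\E_t$ for the joint law of $S$ and $(\sD_x)_x$ in the state $\psi(t)$, and set
\[
u_y(t):=\PP_t(y\in S).
\]
Appending a cell $e$ changes $S$ only inside $e$. Consequently,
\begin{equation}\label{eq:comm}
\text{functions of }S\setminus X\text{ commute with }\cM_X .
\end{equation}

The following theorem is our main technical result. It is proved in Section~\ref{sec:strategy}.

\begin{theorem}[Linear growth]\label{thm:growth}
In the setting of Theorem~\ref{thm:main}, we have $1-u_y(t)\le C_\lambda t^{-1/10}$ whenever $|y|\le c_0\lambda^2t$.
\end{theorem}

\subsection{Out-of-time-ordered correlators: Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}
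The estimate \eqref{eq:main} is Proposition~\ref{prop:N}, and \eqref{eq:outer} is proved in Section~\ref{sec:outer}. The bound \eqref{eq:inner} follows from Theorem~\ref{thm:growth} and the inequality
\begin{equation}\label{eq:Fu}
F(y,t)^2\le1-u_y(t),
\end{equation}
which we now prove on any graph and for any $\lambda$. Write $U=U(t)$. Since $U$ neither creates nor removes one-point labels, cyclicity of $\tau$ gives
\[
F(y,t)=\tau(w_0U^*w_yUw_0U^*w_yU)=\big\langle l_yUl_0\Omega,\;Ul_0U^*l_yU\Omega\big\rangle .
\]
Call a word \emph{linked} if it has a subsequence that starts with $\{0\}$, ends with $\{y\}$, and in which consecutive cells intersect. This property is not affected by exchanging adjacent disjoint cells, nor by appending an edge. Hence the projection $Q$ onto linked configurations is well defined and commutes with $U$.

In $l_0U^*l_yU\Omega$, the only cell $\{0\}$ comes last. Thus $Q$ annihilates the unit vector $Ul_0U^*l_yU\Omega$. On the other hand, $Ul_0\Omega$ is $\psi(t)$ with an inert layer at the bottom of the stack at $0$. A word $(\{0\},e_1,\dots,e_n,\{y\})$ with edges $e_j$ is linked exactly when $y\in S$. Therefore $\|(1-Q)l_yUl_0\Omega\|^2=1-u_y(t)$, and \eqref{eq:Fu} follows from the Schwarz inequality. \qed

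\section{Flux strategy: Proof of Theorem~\ref{thm:growth}}\label{sec:strategy}

For an edge $e=\{x,y\}$, let $\Pi_{xy}:=\one(x\in S,\,y\notin S)$ and $\psi_{xy}:=\Pi_{xy}\psi$. By the definition of $S$, we have $[\one(y\in S),l_e]=l_e\Pi_{xy}$. The on-site terms and the edges not containing $y$ commute with $\one(y\in S)$. Hence
\[
\dot u_y=2\lambda\sum_{x\sim y}\Re\,\ii\langle\Pi_{xy}\psi,l_e^*\psi\rangle .
\]
We insert \eqref{eq:renewal}. Since $k_e(t)\in\cM_{\Lambda\setminus e}$ commutes with $\Pi_{xy}$ by \eqref{eq:comm}, we obtain the \emph{flux identity}
\begin{equation}\label{eq:flux}
\dot u_y(t)=2\lambda^2\sum_{x\sim y}\Re\int_0^t\big\langle\psi_{xy}(t),k_e(t-s)\psi_{xy}(s)\big\rangle\,\dd s .
\end{equation}
We exploit it in three steps.
\begin{itemize}
\item[\bf1.] \textbf{A priori bound.} A given edge is rarely on the boundary of $S$.
\item[\bf2.] \textbf{Positivity of the flux.} After averaging in time, each boundary edge contributes a non-negative growth rate.
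\item[\bf3.] \textbf{Peierls argument.} On large components of the boundary, these rates are bounded below on average.
\end{itemize}

\begin{proposition}[Step 1: A priori bound]\label{prop:apriori}
In the setting of Theorem~\ref{thm:graph}, every edge $e$ satisfies
\[
\frac1T\int_0^T\PP_t(e\in\partial S)\,\dd t\le C_\lambda T^{-2/5},\qquad T\ge1,
\]
with a constant depending only on $\lambda$, $\Delta$ and $\rho$.
\end{proposition}

If $y\notin S$, then every path from $0$ to $y$ meets $\partial S$. Thus Propositions~\ref{prop:N} and~\ref{prop:apriori}, together with \eqref{eq:Fu}, already prove Theorem~\ref{thm:graph}.

For the other two steps, $\Lambda$ is the torus with $d\ge2$, and $\lambda$ is sufficiently small. Fix $T\ge1$ and a non-negative $\varphi_0\in C_c^\infty(-1,1)$ with $\int\varphi_0^2=1$. Define the time average and the \emph{rate operator} by
\[
\overline g(t):=\frac1T\int\varphi_0\Big(\frac{s-t}T\Big)^2g(s)\,\dd s\quad\text{for }t\in[2T,3T],\qquad\quad
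\sR_e:=\int_\R k_e(s)U(-s)\,\dd s .
\]

\begin{proposition}[Step 2: Positivity of the flux]\label{prop:pos}
For all $y\in\Lambda$ and $t\in[2T,3T]$,
\begin{align}
\partial_t\overline u_y(t)&\ge c\lambda^2\sum_{x\sim y}\overline{\|\Pi_{xy}\sR_{\{x,y\}}\psi\|^2}(t)-C_\lambda T^{-6/5},\label{eq:pos}\\
u_y(5T)&\ge\overline u_y(3T)-C_\lambda T^{-1/5}.\label{eq:mono}
\end{align}
\end{proposition}

Call two edges \emph{adjacent} if they lie on a common plaquette. A \emph{contour} is a connected component of $\partial S$ for this relation. Let $\gamma_e$ be the contour containing $e$, with $\gamma_e:=\emptyset$ if $e\notin\partial S$. Set $\ell:=T^{1/10}$. A weight $\theta:\Lambda\to(0,\infty)$ is \emph{admissible} if
\[
\sum_x\theta_x\le C_d\qquad\text{and}\qquad\theta_x\le C_d\big(1+|x-x'|/\ell\big)^{2d+2}\theta_{x'}\quad\text{for all }x,x',
\]
where $C_d$ is a sufficiently large dimensional constant. For an edge we put $\theta_e:=\min_{x\in e}\theta_x$.

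\begin{proposition}[Step 3: Peierls argument]\label{prop:peierls}
For every admissible $\theta$ and every $t$,
\[
\sum_e\theta_e\big\|\one(e\in\partial S)\,\sR_e\psi(t)\big\|^2\ge c\sum_e\theta_e\,\PP_t(|\gamma_e|\ge\ell)-CT^{-6/5}.
\]
\end{proposition}

Steps 1 and 2 are proved in Section~\ref{sec:pos}, and Step 3 in Section~\ref{sec:peierls}.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Bounded times are trivial. By \eqref{eq:mono}, it suffices to find $C_1$, independent of $\lambda$, such that
\begin{equation}\label{eq:goal}
\overline u_y(3T)\ge1-C_\lambda T^{-1/10}\qquad\text{for }|y|\le\lambda^2T/C_1 .
\end{equation}
Proposition~\ref{prop:apriori} gives
\begin{equation}\label{eq:lip}
|\overline u_x(t)-\overline u_{x'}(t)|\le C_\lambda|x-x'|\,T^{-2/5}.
\end{equation}
Since $u_0=1$, this proves \eqref{eq:goal} if $L<10\ell$. So we assume that $L\ge10\ell$.

\emph{Small contours are closed surfaces.} Identify $S$ with the periodic union of the unit cubes in $\R^d$ centered at its points. Its boundary faces correspond to the edges of $\partial S$. A contour $\gamma$ with $|\gamma|<\ell$ lifts to a finite set of edges of $\Z^d$. Consider the discrete one-form that equals the gradient of $\one_S$ on this set and vanishes elsewhere. By the definition of adjacency, its circulation around every plaquette is zero, so it is the gradient of a function on $\Z^d$. This function is constant outside a box, because the complement of a box is connected for $d\ge2$. Summing along coordinate lines, we find that the outward normals of the faces of $\gamma$ add up to zero.

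\emph{Coarse graining.} Let $K(\xi):=c(1+|\xi|^2)^{-d-1}$, normalized to have integral one, and let $\widetilde K(\xi):=(1+|\xi|^2)^{1/2}K(\xi)$. For $\xi_0\in\R^d$ and $r\ge\ell$, let $\theta_y$ be the integral of $r^{-d}K((\xi-\xi_0)/r)$ over all periodic copies of the cube at $y$. Define $\widetilde\theta$ in the same way from $\widetilde K$. Both weights are admissible. Set
\[
v(\xi_0,r,t):=\sum_y\theta_y\overline u_y(t).
\]
Consider a vector field $X(\xi)=r^{-d}X_1((\xi-\xi_0)/r)$ with $|X_1|+|\nabla X_1|\lesssim K$. We apply the divergence theorem to $S$. On each lift of a small contour we may subtract a constant vector from $X$. This gives
\[
\Big|\int\one_S\operatorname{div}X\Big|\lesssim\sum_{e\in\partial S}\theta_e\Big(\one(|\gamma_e|\ge\ell)+\frac\ell r\Big).
\]
We take the expectation and the time average, and apply Steps 1--3, recalling that $\Pi_{xy}+\Pi_{yx}=\one(e\in\partial S)$. Regarding $\overline u$ as a periodic function that is constant on cubes, we obtain
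\begin{equation}\label{eq:div}
\Big|\int\overline u\operatorname{div}X\Big|\le\frac{C_1}{\lambda^2}\sum_y\theta_y\,\partial_t\overline u_y+C_\lambda\Big(T^{-6/5}+\frac{T^{-3/10}}r\Big).
\end{equation}
The same holds with $\widetilde K,\widetilde\theta$ in place of $K,\theta$.

\emph{Changing the scale.} For $X_1=\xi K$, the left-hand side of \eqref{eq:div} is $|\partial_rv|$. Using the weight $\widetilde\theta$ and the trivial bound $|\partial_t\overline u_y|\lesssim1/T$, we get $|\partial_rv|\le C_\lambda(T^{-1}+T^{-3/10}/r)$. By \eqref{eq:lip}, $|v(y,\ell,t)-\overline u_y(t)|\le C_\lambda T^{-3/10}$. Integrating from $r=\ell$ to $r_1:=T^{4/5}$ yields
\begin{equation}\label{eq:scale}
|v(y,r_1,t)-\overline u_y(t)|\le C_\lambda T^{-1/5}\qquad\text{for all }y\in\Lambda,\ t\in[2T,3T].
\end{equation}

\emph{Moving the center.} Now let $X_1$ be $K$ times a unit vector, and take $r=r_1$. Then \eqref{eq:div} reads
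\[
\partial_tv\ge\frac{\lambda^2}{C_1}|\nabla_{\xi_0}v|-C_\lambda T^{-11/10}.
\]
We integrate along the segment from $(\xi_0,t)=(0,2T)$ to $(y,3T)$, whose speed is at most $\lambda^2/C_1$. This gives $v(y,r_1,3T)\ge v(0,r_1,2T)-C_\lambda T^{-1/10}$. Together with \eqref{eq:scale} and $u_0=1$, it proves \eqref{eq:goal}.
\end{proof}

\section{Positivity of the flux: Proofs of Propositions~\ref{prop:apriori} and~\ref{prop:pos}}\label{sec:pos}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $e=\{x,y\}$, $\Pi:=\Pi_{xy}$, $\eta:=1/T$ and $z:=E+\ii\eta$. Set
\[
G:=(\sH-z)^{-1},\qquad h:=\tr_e(\Im G)\ge0 .
\]
The operator $h$ plays two roles. It is the crossing rate of $e$, and it is also a density of states. Thus states with a small rate are rare.

Multiply \eqref{eq:flux} by $\ee^{-2\eta t}$ and integrate over $t>0$. The left-hand side is at most one. On the right we use Plancherel's theorem and $\int_0^\infty\ee^{\ii zt}U(t)\dd t=-\ii G$. Every neighbour of $y$ gives a non-negative contribution, so
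\begin{equation}\label{eq:rate}
\int_\R\langle\Pi G\Omega,h\,\Pi G\Omega\rangle\,\dd E\le\frac\pi{\lambda^2}.
\end{equation}
For $\delta>0$, the projection $\chi:=\one(h\le\delta)$ belongs to $\cM_{\Lambda\setminus e}$ and commutes with $\Pi$. Hence
\begin{equation}\label{eq:split}
\|\Pi G\Omega\|^2\le\delta^{-1}\langle\Pi G\Omega,h\,\Pi G\Omega\rangle+\|\chi G\Omega\|^2 .
\end{equation}

By Lemma~\ref{lem:alg}, every projection $q\in\cM_{\Lambda\setminus e}$ satisfies $\eta\|qG\Omega\|^2=\tau(q\,\Im G)=\tau(qh)$. Write $\sH=\sH'+V$, where $V$ collects the terms that meet $e$. Take $q:=\one(|\sH'-E|\le M)$ with $M\ge1$. Since $\chi h\le\delta$ and $\chi h\le h$,
\[
\eta\|\chi G\Omega\|^2=\tau(\chi h)\le\delta\,\tau(q)+\tau((1-q)h)=\delta\,\tau(q)+\eta\|(1-q)G\Omega\|^2 .
\]
Clearly $\int\tau(q)\dd E=2M$. For the last term, write $G\Omega=G'\Omega-G'VG\Omega$ with $G':=(\sH'-z)^{-1}$. Since $\tau$ is a trace, $\|V\psi(t)\|=\|V\Omega\|\le C_\lambda$, and so $\eta\int\|VG\Omega\|^2\dd E\le C_\lambda$. Moreover, $\|(1-q)G'\|\le1/M$ and $\int\|(1-q)G'\Omega\|^2\dd E\le2/M$. Combining these bounds with \eqref{eq:rate}--\eqref{eq:split}, we find
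\[
\frac1T\int_0^T\|\psi_{xy}(t)\|^2\dd t\lesssim\eta\int\|\Pi G\Omega\|^2\dd E\le C_\lambda\Big(\frac\eta\delta+\delta M+\frac\eta M+\frac1{M^2}\Big).
\]
Choose $\delta=\eta^{3/5}$ and $M=\eta^{-1/5}$, and add the two orientations of $e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pos}]
By Lemma~\ref{lem:decay}, convolution with $k_e$ has norm at most $C$ on $L^2(\R;\cH)$. It is a positive operator, because $\langle\zeta,k_e*\zeta\rangle_{L^2}=\|\int U(-s)m_e\zeta(s)\dd s\|^2$ for compactly supported $\zeta$. Therefore
\begin{equation}\label{eq:square}
\langle\zeta,k_e*\zeta\rangle_{L^2}\ge c\,\|k_e*\zeta\|_{L^2}^2 .
\end{equation}

Let $0\le\varphi\lesssim1$ have Lipschitz constant $O(1/T)$, and put $\zeta_{xy}:=\one_{[0,5T]}\varphi\,\psi_{xy}$. Multiply \eqref{eq:flux} by $\varphi(t)^2$, integrate over $[0,5T]$, and replace $\varphi(t)^2$ by $\varphi(t)\varphi(s)$ on the right. Since $\int|s|\|k_e(s)\|\dd s\lesssim1$, the error for each $x$ is at most
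\[
\frac CT\int_0^{5T}\|\psi_{xy}(t)\|\,\dd t\le C_\lambda T^{-1/5},
\]
by Proposition~\ref{prop:apriori} and the Schwarz inequality. Using $k_e(-s)=k_e(s)^*$ and \eqref{eq:square}, we obtain
\begin{equation}\label{eq:cut}
\int_0^{5T}\varphi^2\,\dot u_y\,\dd t\ge c\lambda^2\sum_{x\sim y}\|k_e*\zeta_{xy}\|_{L^2}^2-C_\lambda T^{-1/5}.
\end{equation}

First take $\varphi(s)=\varphi_0((s-t)/T)$, which is supported in $(T,4T)$. The left-hand side of \eqref{eq:cut} is then $T\partial_t\overline u_y(t)$. Since $\psi(s-s')=U(-s')\psi(s)$ and $\Pi_{xy}$ commutes with $k_e$,
\[
(k_e*\zeta_{xy})(s)=\varphi(s)\,\Pi_{xy}\sR_e\psi(s)+O(1/T).
\]
Keeping only $s\in[0,5T]$ in the $L^2$ norm proves \eqref{eq:pos}.

Next take $\varphi(s)^2=T^{-1}\int_{-\infty}^s\varphi_0((s'-3T)/T)^2\dd s'$. This function is non-negative and its second derivative is $O(T^{-2})$, so $\varphi$ has Lipschitz constant $O(1/T)$. After integration by parts, the left-hand side of \eqref{eq:cut} equals $u_y(5T)-\overline u_y(3T)$. This proves \eqref{eq:mono}.
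\end{proof}

\section{Peierls argument: Proof of Proposition~\ref{prop:peierls}}\label{sec:peierls}

The operators $\sR_e$ commute neither with each other nor with $S$. We compare them with the commuting golden rule rates
\[
\Gamma_e:=2\pi(\rho*\rho)(\sD_x+\sD_y),\qquad e=\{x,y\}.
\]

\begin{lemma}[Locality of the rates]\label{lem:loc}
We have $\sR_e=\Gamma_e+\sum_{r\ge1}\mathcal E_{e,r}$, where $\mathcal E_{e,r}\in\cM_{B_r(e)}$ and $\|\mathcal E_{e,r}\|\lesssim\lambda^{1/2}r^{1-p}$.
\end{lemma}

\begin{proof}
For $r\ge1$, let $U_r$ be the evolution in which only the edges inside $B_r(e)$ are kept. Let $U_0$ be the evolution without any edges. Put $J_r(s):=m_e^*U_r(s)m_eU_r(-s)$. The on-site terms outside $B_r(e)$ cancel, so $J_r(s)\in\cM_{B_r(e)}$. For large $r$ we have $\int J_r=\sR_e$. By \eqref{eq:rel},
\[
J_0(s)=\Big(\int\ee^{-\ii sE}\rho(E)\dd E\Big)^2\ee^{\ii s(\sD_x+\sD_y)},
\]
so $\int J_0=\Gamma_e$. Set $\mathcal E_{e,r}:=\int(J_r-J_{r-1})$. For $|s|\le r\lambda^{-1/4}$ we apply \eqref{eq:LR} to $Z=m_e$, and for larger $|s|$ we use Lemma~\ref{lem:decay}. This gives
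\[
\|\mathcal E_{e,r}\|\lesssim r\lambda^{-1/4}(C\lambda^{3/4})^r+(r\lambda^{-1/4})^{1-p}\lesssim\lambda^{1/2}r^{1-p}.\qedhere
\]
\end{proof}

Inserting this lemma directly would create an error proportional to the volume of $S$, because $S$ may contain many small cold holes. The gain is only proportional to its surface. We therefore first discard the small contours, which is allowed because every term in Proposition~\ref{prop:peierls} is non-negative. The cutoff is soft, so that it is stable under local changes of $S$. Define
\[
\kappa_e:=\min\{1,|\gamma_e|/\ell\}^{12},\qquad\text{so that}\qquad\one(|\gamma_e|\ge\ell)\le\kappa_e\le\one(e\in\partial S).
\]

\emph{Removing the non-commuting part.} Let $\kappa_{e,r}(S)$ be the maximum of $\kappa_e(S')$ over all $S'\subset\Lambda$ that agree with $S$ outside $B_r(e)$. By \eqref{eq:comm}, it commutes with $\mathcal E_{e,r}$. Hence
\[
\|\kappa_e\mathcal E_{e,r}\psi\|\le\|\kappa_{e,r}\mathcal E_{e,r}\psi\|\le\|\mathcal E_{e,r}\|\,\|\kappa_{e,r}\psi\| .
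\]
Lemma~\ref{lem:loc} and the Schwarz inequality now give
\begin{equation}\label{eq:p1}
\|\one(e\in\partial S)\sR_e\psi(t)\|^2\ge\|\kappa_e\sR_e\psi(t)\|^2\ge\frac12\E_t\,\kappa_e^2\Gamma_e^2-C\lambda\sum_{r\ge1}r^{1-p}\,\E_t\,\kappa_{e,r}^2 .
\end{equation}

Let $S'$ be as above, and let $\gamma'$ be its contour through $e$. At most $Cr^d$ edges of $\gamma'$ meet $B_r(e)$. Every other edge of $\gamma'$ is connected within $\partial S$ to an edge $f$ at distance at most $r+2$ from $e$. Thus $|\gamma'|\lesssim r^d\max\{1,\max_f|\gamma_f|\}$, and
\[
\kappa_{e,r}^2\lesssim r^{24d}\Big(\ell^{-24}+\sum_{f:\,\mathrm{dist}(f,e)\le r+2}\kappa_f^2\Big).
\]
Summing this against $\theta_e$ costs a further factor $r^{3d+2}$, by admissibility. Since $1-p+27d+2\le-3$, we conclude that
\begin{equation}\label{eq:p2}
\sum_e\theta_e\sum_{r\ge1}r^{1-p}\kappa_{e,r}^2\lesssim\ell^{-24}+\sum_e\theta_e\kappa_e^2 .
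\end{equation}

\emph{The classical estimate.} Since $\tau$ is a trace, the $\sD_x$ are independent with law $\rho$ under $\PP_t$, for every $t$. This is all we use about the energies. Their correlation with $S$ may be arbitrary.

Call an edge \emph{cold} if $\Gamma_e<\delta$. The probability $\epsilon(\delta)$ of this event tends to zero with $\delta$, because $\sD_x+\sD_y$ has density $\rho*\rho$. Let $n_0:=\lceil T^{1/20}\rceil$. Call $e$ \emph{exceptional} if it belongs to a connected set of at least $n_0$ edges, at least half of which are cold. There are at most $C^n$ connected sets of $n$ edges through $e$. If half of such a set is cold, it contains at least $n/(8d)$ pairwise disjoint cold edges, and disjoint edges are independent. We can therefore fix $\delta=\delta(d,\rho)$ so that
\[
\PP_t(e\text{ is exceptional})\le\sum_{n\ge n_0}(2C)^n\epsilon(\delta)^{n/(8d)}\le\ee^{-n_0}.
\]

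Every contour with at least $n_0$ edges splits into connected pieces with at least $n_0$ edges and diameter $O(n_0)$. Indeed, take a maximal family of disjoint connected subsets of size $n_0$. The components of the remainder have fewer than $n_0$ edges, and each can be attached to an adjacent member of the family.

On each piece, $\kappa_e$ is constant and $\theta_e$ varies by a bounded factor. Either all edges of the piece are exceptional, or at least half of them have $\Gamma_e\ge\delta$. On contours with fewer than $n_0$ edges, $\kappa_e^2\le(n_0/\ell)^{24}\lesssim T^{-6/5}$. It follows that
\begin{equation}\label{eq:p3}
\sum_e\theta_e\,\E_t\,\kappa_e^2\Gamma_e^2\ge c\sum_e\theta_e\,\E_t\,\kappa_e^2-CT^{-6/5}.
\end{equation}

Finally, sum \eqref{eq:p1} against $\theta_e$ and insert \eqref{eq:p2}--\eqref{eq:p3}. For $\lambda\le\lambda_0(d,\rho)$, the term of order $\lambda$ is absorbed. This proves Proposition~\ref{prop:peierls}. \qed

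\section{Decay of memory: Proofs of Lemma~\ref{lem:decay} and of the outer cone}

\subsection{Positive commutator: Proof of Lemma~\ref{lem:decay}}\label{sec:memory}
The first inequality holds because $\tr_y$ is a contraction. For the second we may assume $t\ge1$, since negative times follow by taking adjoints.

The subspace of $\mathfrak F$ on which the stack at $x$ contains a label $\circ$ is invariant under $U(s)$. On this subspace, let $\sT$ be multiplication by the sum of the clocks at $x$ above the topmost $\circ$. For smooth bounded $f$ with bounded derivative, $\ii[\sD_x,f(\sT)]=f'(\sT)$. The only other terms of $\sH$ that fail to commute with $\sT$ are the $w_e$ with $x\in e$.

Take $f(b):=\int_b^\infty(1+b'^2)^{-p-1/2}\dd b'$. Then
\[
|f(b+\sigma)-f(b)|\lesssim(1+|\sigma|)^{2p+2}\,|f'(b)|^{1/2}|f'(b+\sigma)|^{1/2}.
\]
The operator $l_e$ adds to $\sT$ a new clock $\sigma$ in the state $\phi$, and $(1+|\sigma|)^{2p+2}\phi\in L^2$. The Schwarz inequality therefore gives
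\[
\big|\langle\xi,[f(\sT),w_e]\xi\rangle\big|\lesssim\langle\xi,|f'(\sT)|\xi\rangle,
\]
and the same bound holds for all translates of $f$.

Let $\xi(s):=U(s)m_x\xi_0$ with $\|\xi_0\|=1$, and let $\sT_s:=\sT+t/4-s/2$. Since $f'<0$,
\[
\frac{\dd}{\dd s}\langle\xi(s),f(\sT_s)\xi(s)\rangle\le\Big(-\frac12+C\lambda\Big)\langle\xi(s),|f'(\sT_s)|\xi(s)\rangle\le0
\]
for small $\lambda$. At $s=0$, the expectation equals $\int|\phi(\sigma)|^2f(\sigma+t/4)\dd\sigma\lesssim t^{-2p}$. At $s=t$, we have $f(\sT_t)\ge f(0)\one(\sT\le t/4)$. Hence $\|\one(\sT\le t/4)\xi(t)\|\lesssim t^{-p}$. On the other hand, $\|m_x^*\one(\sT>t/4)\|^2=\int_{t/4}^\infty|\phi|^2\lesssim t^{-2p}$. Together these give $\|m_x^*\xi(t)\|\lesssim t^{-p}$. Deleting edges does not affect the argument. \qed

\subsection{The outer cone: Proof of \eqref{eq:outer}}\label{sec:outer}
We first show that, for every edge $e$ and every continuous $\xi:[0,t]\to\cH$,
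\begin{equation}\label{eq:smooth}
M:=\sup_{I}\Big\|\int_IU(-s)l_e\xi(s)\,\dd s\Big\|\lesssim\|\xi\|_{L^2}+\lambda\|\xi\|_{L^1},
\end{equation}
where $I$ runs over the subintervals of $[0,t]$. The square of the norm in \eqref{eq:smooth} equals
\[
2\Re\iint_{s<s',\ s,s'\in I}\big\langle\xi(s'),l_e^*U(s'-s)l_e\,\xi(s)\big\rangle\,\dd s\,\dd s' .
\]
By \eqref{eq:c2} and Lemma~\ref{lem:decay}, we have in operator norm
\[
l_e^*U(s)l_e=k_e(s)-\ii\lambda\int_0^s\big[l_e^*U(s-b)k_e(b)+k_e(b)U(s-b)l_e\big]\dd b+O(\lambda^2).
\]
The first term contributes $O(\|\xi\|_{L^2}^2)$, and the last contributes $O(\lambda^2\|\xi\|_{L^1}^2)$. In the two middle terms we integrate first over $s'$ and over $s$, respectively. Each of these integrals has norm at most $M$, so these terms contribute $O(\lambda M\|\xi\|_{L^1})$. Solving for $M$ gives \eqref{eq:smooth}.

By \eqref{eq:F}, $1-F(y,t)=\|a(t)-\tr_ya(t)\|_2^2$. Let $\beta_j(t)$ be the maximum of $\|a(t)-\tr_ya(t)\|_2$ over all $|y|\ge j$ and all Hamiltonians obtained from $\sH$ by deleting edges. Then $\beta_0\le1$.

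Fix such a Hamiltonian and $|y|\ge j\ge1$. Let $a'(s)\in\cM_{\Lambda\setminus\{y\}}$ be the evolution of $w_0$ after also deleting the edges at $y$. For $e=\{x,y\}$, put $Z_x(s):=a'(s)-\tr_xa'(s)$. Then $\|Z_x(s)\|_2\le\beta_{j-1}(s)$, and $\tr_xa'(s)\in\cM_{\Lambda\setminus e}$ commutes with $w_e$. Duhamel's formula gives
\[
\|a(t)-\tr_ya(t)\|_2\le\|a(t)-a'(t)\|_2\le2\lambda\sum_{e=\{x,y\}}\Big\|\int_0^tU(-s)w_e\xi_x(s)\,\dd s\Big\|,\qquad\xi_x(s):=Z_x(s)U(s-t)\Omega .
\]
The sum runs over the edges at $y$ that are present. We used that the two terms of the commutator are adjoint to each other, and so have the same norm $\|\cdot\|_2$.

We have $\|\xi_x(s)\|=\|Z_x(s)\|_2$. Split $w_e=l_e+l_e^*$, and bound the first part by \eqref{eq:smooth}. For the second part, note that $Z_x$ does not involve $w_e$ and that $\tr_e(Z_xU)=\tr_x(Z_x\tr_yU)$. Thus \eqref{eq:c1} and Lemma~\ref{lem:decay} give $\|l_e^*\xi_x(s)\|\lesssim\lambda\|Z_x(s)\|_2$. Altogether,
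\[
\beta_j(t)\lesssim\lambda\Big(\int_0^t\beta_{j-1}^2\Big)^{1/2}+\lambda^2\int_0^t\beta_{j-1}.
\]
If $C_0$ is large enough, induction on $j$ yields $\beta_j(t)\le\ee^{C_0\lambda^2t-j}$. This is \eqref{eq:outer}. \qed

\appendix
\section{Additional technical results}

\subsection{Contraction rules: Proof of Lemma~\ref{lem:alg}}\label{app:alg}
Expand a monomial $Z$ into \emph{terms} by replacing each $w_e$ with $l_e$ or $l_e^*$. Each term is a tensor product over the sites and can be simplified at each site by \eqref{eq:rel}. Reading from right to left, regard $l_e$ as an opening and $l_e^*$ as a closing bracket of type $e$. Call a term \emph{$e$-balanced} if its brackets of type $e$ are correctly matched.

For a term $Y$, the operator $m_x^*Ym_x$ vanishes unless all brackets at $x$ cancel by \eqref{eq:rel}. This forces $Y$ to be $e$-balanced for every $e\ni x$. Conversely, if $Y$ is $e$-balanced, no label $e$ survives the simplification, and so $l_e^*Yl_e=m_e^*Ym_e$. Hence
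\begin{equation}\label{eq:bal}
\sum_{Y\ e\text{-balanced}}l_e^*Yl_e=\tr_e(Z).
\end{equation}
Sorting the terms of $l_e^*Z\Omega$ by the bracket that the leftmost $l_e^*$ closes gives \eqref{eq:c1}. In $l_e^*Zl_e$, either the two outer brackets match each other, or at least one of them is matched inside $Z$. Inclusion--exclusion gives \eqref{eq:c2}.

Next, let $Z\in\cM_X$ be a monomial. If it has no factor $w_e$ with $x\in e$, then $\tr_x(Z)\in\cM_{X\setminus\{x\}}$ by \eqref{eq:rel}. Otherwise, write $Z=Z'w_eZ''$ with the rightmost such factor. This factor must open a bracket, so \eqref{eq:bal} gives
\[
\tr_x(Z)=\sum_{Z'=Z_1w_eZ_2}\tr_x\big(Z_1\tr_e(Z_2)Z''\big).
\]
By induction on the number of factors $w$, the operator $\tr_x(Z)$ is a linear combination of monomials in $\cM_{X\setminus\{x\}}$ with no more such factors than $Z$. By weak continuity, $\tr_x(\cM_X)\subset\cM_{X\setminus\{x\}}$. Since the isometry $m_x$ commutes with $\cM_{\Lambda\setminus\{x\}}$, the map $\tr_x$ is a conditional expectation. It preserves $\tau$, because a layer with label $\circ$ at the bottom of a stack is inert. The statements for edges follow from $\tr_e=\tr_x\tr_y$.

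Finally, let $Z_N$ be obtained from a monomial $Z$ by replacing the $w_e$ with independent GUE matrices acting on the cells $e$, and $\sD_x$ with $D_x=\mathrm{diag}(E_{x,i})$. The GUE covariance on an edge is the product of the GUE covariances on its two sites. Wick's formula and the genus expansion at each site therefore give (cf.\ the stacked diagrams of \cite{ML})
\begin{equation}\label{eq:wick}
\E\langle Z_N\rangle=\sum_\pi\prod_{x\in\Lambda}\Big(N^{-2\mathsf g_x(\pi)}\;\E\prod_{\mathsf f}\langle g_{\mathsf f}(D_x)\rangle\Big).
\end{equation}
Here $\pi$ runs over the pairings of equal factors $w_e$, and $\mathsf g_x(\pi)$ is the genus of its restriction to the cells containing $x$. The index $\mathsf f$ runs over the faces of this restriction, and $g_{\mathsf f}$ is the product of the functions of $D_x$ along $\mathsf f$.

As $N\to\infty$, only the pairings that are non-crossing at every site survive, with weight $\prod\int g_{\mathsf f}\rho$. By \eqref{eq:rel}, these are exactly the contributions to $\langle\Omega,Z\Omega\rangle$. Thus $\tau(Z)=\lim_N\E\langle Z_N\rangle$, and $\tau$ is a trace. \qed

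\subsection{Finite-$N$ corrections: Proof of Proposition~\ref{prop:N}}\label{app:N}
We prove the bound $Cn^8(t+\log N)^8/N$ on a graph with $n$ sites and bounded degrees. The constants are uniform for $\lambda$ in bounded sets.

This bound implies \eqref{eq:main} on the torus. Indeed, take $r=\lceil C(t+\log N)\rceil$ and delete all edges at distance at least $r-1$ from $0$. By \eqref{eq:LR}, both $\cC_{A,B}(t)$ and $F(y,t)$ change by $O(1/N)$, provided that $\|W_e\|\le3$ for the edges meeting $B_r(0)$. This condition fails with probability $O(r^d/N)$, by the standard norm bound for Wigner matrices \cite{EY}. After the deletion, only $n\lesssim r^d$ sites are relevant.

\emph{Reduction to GUE.} Write $\cC:=\cC_{A,B}(t)$ and $f:=(\cC-\langle A^2\rangle\langle B^2\rangle[1-F])^2$. Let $\partial_{ij}$ be the Wirtinger derivative in the $(i,j)$ entry of $W_e$. By Duhamel's formula, each derivative inserts a matrix unit $\Delta^{ij}$, whose normalized trace norm is $N^{-2}$. So the derivatives of $\cC$ and $f$ of order $k\in\{1,2,3\}$ are $O((1+t)^kN^{-2})$. The Schwarz inequality for the blocks of $X$ and $Y$ gives $\sum_{ij}|\langle X\Delta^{ij}Y\Delta^{ij}\rangle|\le\|X\|\|Y\|$. Hence $\sum_{ij}|\partial_{ij}^2f|\lesssim(1+t)^2$.

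Interpolate by $\sqrt\alpha\,W_e+\sqrt{1-\alpha}\,W_e^{\rm GUE}$, and apply the cumulant expansion to $\partial_\alpha\E f$. The terms $\partial_{ij}\partial_{ji}f$ with $i\ne j$ cancel. For each edge, the other second-order terms are $O((1+t)^2N^{-2})$, and the remainder is $O(N^4\cdot N^{-3}\cdot(1+t)^3N^{-2})$. We may therefore assume that all $W_e$ are GUE, at the cost $O(n(1+t)^3/N)$.

\emph{The variance.} Conjugate by $\bigotimes_xO_x$. This preserves the law of the $W_e$, makes the $D_x$ diagonal, and replaces $A,B$ by $O_0^*AO_0$ and $O_y^*BO_y$. We bound the variance of $\cC$ by tensorization.
\begin{itemize}
\item Each $W_e$ contributes $O((1+t)^2N^{-2})$, by the Gaussian Poincar\'e inequality.
\item The matrices $O_0,O_y$ contribute $O(N^{-2})$. Indeed, $\cC$ is $CN^{-1/2}$-Lipschitz in their Hilbert--Schmidt norm, and the Poincar\'e constant of $U(N)$ is $O(1/N)$ \cite{Mec}.
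\item Each $E_{x,i}$ contributes $O(t^2N^{-2})$, since $\cC$ is $Ct/N$-Lipschitz in this variable.
\end{itemize}
Hence $\mathrm{Var}\,\cC\lesssim n(1+t)^2/N$.

\emph{The mean.} Averaging over $O_0,O_y$ gives $\E\langle A(t)^2B^2\rangle=\langle A^2\rangle\langle B^2\rangle$. Let $W_0,W_y$ be independent GUE matrices on the sites $0$ and $y$. Schur's lemma and $\langle A\rangle=0$ give
\[
\E\,(O_0^*AO_0)^{\otimes2}=\frac{\langle A^2\rangle}{1-N^{-2}}\big(\E\,W_0^{\otimes2}-N^{-2}\big),
\]
and likewise for $B$. Thus $\E\,\cC=\langle A^2\rangle\langle B^2\rangle(1-F_N)+O(N^{-2})$, where $F_N:=\E\langle W_yW_0(t)W_yW_0(t)\rangle$.

The $2j$-th moment of a GUE matrix is at most $(2j-1)!!$ in every dimension. So $|F_N|\le3$, and the Dyson series of $F_N$ converges uniformly in $N\ge1$. By \eqref{eq:wick}, $F_N\to F(y,t)$.

\emph{The rate of convergence.} Here we follow \cite{CGTV,CGV}. Set $q:=\lceil Cn^2(t+\log N)^2\rceil$. In every local dimension $N'\ge1$, we have $(\E\langle H^{2j}\rangle)^{1/(2j)}\lesssim n\sqrt j$. Replace the four exponentials in $F_{N'}$ by their Taylor polynomials of degree $q-1$. By H\"older's inequality, this changes $F_{N'}$ by $O((Cnt/\sqrt q)^q)=O(2^{-q})$, uniformly in $N'$.

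The result has the form $P(1/N')$, where $P$ is a polynomial of degree $q'\lesssim q$. This follows from \eqref{eq:wick}, since the expectation of a product of $j$ empirical moments of an i.i.d.\ sample of size $N'$ is a polynomial in $1/N'$ of degree less than $j$.

We know that $|P(1/N')|\le C$ for all $N'\ge1$. In the interval $I=[0,1/(2q'^2)]$, every point is within $1/(8q'^4)$ of some $1/N'\in I$. Markov's inequality for polynomials states that $\sup_I|P'|\le4q'^4\sup_I|P|$. Hence $\sup_I|P|\le C+\frac12\sup_I|P|$, and so $\sup_I|P'|\lesssim q^4$. It follows that $|P(1/N)-P(0)|\lesssim q^4/N$; this is trivial if $1/N\notin I$. Letting $N'\to\infty$ shows that $|P(0)-F|\lesssim2^{-q}$. Therefore $|F_N-F|\lesssim\min\{1,q^4/N\}$.

Adding the variance, the squared bias and the cost of the reduction to GUE completes the proof. \qed

\end{document}
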